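\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs}

\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\Cx{\mathbb{C}}
\newcommand\bH{\mathbb{H}}
\newcommand\bP{\mathbb{P}}
\newcommand\sF{\mathscr{F}}
\newcommand\sE{\mathscr{E}}
\newcommand\Ho{\mathrm{H}}
\newcommand\Aff{\mathrm{Aff}}
\newcommand\pd{\partial}
\newcommand\db{\bar{\partial}}
\newcommand\dF{d_{\sF}}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\begin{abstract}
A compact K\"ahler manifold of dimension at least $3$ contains no smooth closed Levi-flat hypersurface with positive normal bundle. We settle the corresponding existence problem for abstract Levi-flat CR manifolds. Compact examples exist in every dimension, and attain the Adachi--Brinkschulte bound on the Diederich--Forn{\ae}ss index. In real dimension at least $5$, positivity nevertheless determines the type of the transverse geometry: the Levi foliation has a unique transversely affine structure, its leaves in the universal cover are the fibres of the developing map, and it is minimal.
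\end{abstract}

\title{Levi-flat manifolds with positive normal bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

In \cite{LN} and \cite{Siu}, Lins Neto and Siu proved that complex projective space of dimension at least $3$ contains no closed Levi-flat hypersurface, in the real analytic and smooth categories respectively. The normal bundle of such a hypersurface would have positive curvature along the leaves, and Brunella \cite{Bru} isolated this property as the obstruction. He ruled it out in any compact K\"ahler manifold of dimension at least $3$, provided that the Levi foliation extends holomorphically to a neighbourhood. Ohsawa \cite{Ohs} weakened the curvature hypothesis, and Biard and Iordan \cite{BI} treated smooth hypersurfaces.

These theorems all depend on an ambient manifold, whereas positivity of the normal bundle makes sense on any Levi-flat CR manifold $M$. This leaves the problem of deciding whether a compact $M$ of dimension $2n+1\ge 5$ can have positive normal bundle, and of describing its foliation if so. There is a quantitative form of the problem. Adachi and Brinkschulte \cite{AB} showed that the Diederich--Forn{\ae}ss index of $M$, which is non-zero exactly when the normal bundle is positive, is at most $1/(n+1)$; Fu and Shaw \cite{FS} independently obtained this bound for boundaries of Stein domains. It is sharp for $n=1$, but I know of no example in the literature with non-zero index and $n\ge2$.

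We will see that examples exist for every $n$, with index exactly $1/(n+1)$. They come from totally real number fields, and their foliations are transversely affine. Our main result is that the latter property is unavoidable. If $n\ge 2$ and the normal bundle is positive, then the leaves in the universal cover are precisely the fibres of a smooth submersion onto $\R$, which is equivariant for a non-abelian group of affine transformations. This fails for $n=1$.

The examples are real analytic hypersurfaces in compact complex manifolds. They therefore contradict the main theorem of \cite{Bri}, which as I understand it asserts non-existence in arbitrary complex manifolds of dimension at least $3$. They are given by explicit formulae which can be checked in a few lines. There is no conflict with the theorems for compact K\"ahler manifolds.

Our method is to apply the K\"ahler identities along the leaves, with transverse densities as infinite-dimensional coefficients. The lack of an invariant transverse measure would ordinarily obstruct integration by parts. For densities of weight $s$, however, weight $\frac12$ is used up in making the integrals well defined, and the remaining $s-\frac12$ behaves like a negative line bundle. The obstruction to an affine structure has weight $1$, so lies within the range of the resulting vanishing theorem. Leafwise $L^2$ estimates on Levi-flat manifolds go back to Ohsawa and Sibony \cite{OS}, who applied them to high powers of a positive line bundle. Here we need the precise range of weights.

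In \S\ref{possn} we introduce a curvature condition slightly weaker than positivity, and show that it allows us to push any path in a direction where holonomy contracts (Lemma \ref{push}). In \S\ref{cohosn} we solve the leafwise equation $\dF u=a$ in $L^2$ (Proposition \ref{L2sol}), and use the contractions to prove that the solution is smooth (Theorem \ref{vanish}).

The main results are in \S\ref{affsn}. Theorem \ref{affthm} gives the affine structure, and Theorem \ref{devthm} describes the developing map and shows that every leaf is dense. Corollaries \ref{topcor} and \ref{algcor} give topological and arithmetic consequences. The examples are constructed in \S\ref{exsn} (Theorem \ref{exthm}), which only relies on the definitions of \S\ref{possn}, and Corollary \ref{DFcor} computes their index.

\subsection*{Notation}

Smooth means $C^\infty$. We write $\bH$ for the upper half plane, and $\Aff^+(\R)$ for the group of maps $t\mapsto at+b$ with $a>0$. Foliations are assumed to be co-oriented, which can always be arranged on a double cover.

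\tableofcontents

\section{Positivity and contraction}\label{possn}

\subsection{Curvature of the normal bundle}

\begin{definition}
A \emph{Levi-flat manifold} of dimension $2n+1$ is a manifold $M$ with an atlas of charts $(z,t)\in\Cx^n\times\R$ whose transition maps
\[
(z,t)\mapsto (z'(z,t),t'(t))
\]
are smooth, holomorphic in $z$, and satisfy $dt'/dt>0$. The level sets of $t$ define the \emph{Levi foliation} $\sF$, with normal bundle $N=TM/T\sF$. We write $\dF=\pd+\db$ for the exterior derivative along the leaves.
\end{definition}

By the complex Frobenius theorem \cite{Nir}, this is the same as a smooth co-oriented CR manifold of hypersurface type with vanishing Levi form. Throughout, $M$ will be compact, connected and without boundary.

A metric on $N$ amounts to a $1$-form $\eta$ given locally by $\eta=e^{-\varphi}dt$. Under a change of chart we have
\begin{equation}\label{trans}
\varphi'=\varphi+\log(dt'/dt),
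\end{equation}
so the leafwise forms
\[
\beta:=\dF\varphi,\qquad \Theta:=i\pd\db\varphi
\]
are globally defined. The form $2\Theta$ is the curvature of $N\otimes\Cx$ along the leaves. Measured with respect to $\eta$, the derivative of holonomy along a leafwise path $\gamma$ is $\exp(-\int_\gamma\beta)$.

\begin{definition}\label{posdef}
Say that $N$ is \emph{positive} if $\eta$ can be chosen with $\Theta>0$.

A \emph{leafwise K\"ahler form} is a positive leafwise $(1,1)$-form $\omega$, smooth on $M$, with $\dF\omega=0$. For $n\ge 2$, say that $N$ is \emph{$\omega$-positive} if $\eta$ can be chosen so that the eigenvalues $\lambda_1,\ldots,\lambda_n$ of $\Theta$ with respect to $\omega$ satisfy
\[
\kappa:=\min_M\,\min_j\,\sum_{k\ne j}\lambda_k>0.
\]
\end{definition}

If $N$ is positive and $n\ge2$, then it is $\omega$-positive for $\omega=\Theta$. Given any leafwise K\"ahler form, it also suffices for $\Theta$ to be semipositive and everywhere of rank at least $2$. Observe that $\kappa>0$ implies $\sum_k\lambda_k>0$.

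From now until the end of \S\ref{affsn}, we assume that $n\ge2$, and fix $\omega$ and $\eta$ with $\kappa>0$.

\subsection{Pushing paths along the leaves}

The next lemma plays the role of the index estimate in the Andreotti--Frankel proof of the Lefschetz theorem \cite{AF}.

\begin{lemma}\label{push}
For every continuous path $\sigma\colon[0,1]\to M$ and every $T>0$, there is a continuous map $H\colon[0,1]^2\to M$ with $H(\tau,0)=\sigma(\tau)$, such that each $H(\tau,-)$ is a piecewise smooth leafwise path with
\[
\int_{H(\tau,-)}\beta\ge T.
\]
\end{lemma}
\begin{proof}
It is enough to prove this for a single $T>0$ independent of $\sigma$, since we may then repeat the construction with the path $H(-,1)$.

Let $\nabla$ be the Levi-Civita connection of the leaves. Since $\omega$ is K\"ahler, the Hessian of $\varphi$ decomposes as
\[
(\nabla\beta)(v,v)=h(v)+\re q(v),
\]
where $h(v)=\Theta(v,iv)$ and $q$ is a complex quadratic form on $T\sF$. By Taylor's formula and compactness, there is a constant $C$ such that the leafwise geodesic $\gamma_v$ of length $r$ with initial unit vector $v$ satisfies
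\begin{equation}\label{taylor}
\int_{\gamma_v}\beta\ge r\beta(v)+\tfrac12r^2\bigl(h(v)+\re q(v)\bigr)-Cr^3.
\end{equation}
Set $c=\kappa/n$, and fix $r>0$ with $Cr\le c/8$.

Take $\epsilon>0$ and trivialise the Hermitian bundle $\sigma^*T\sF$. We will use three times the fact that a path in a real vector space can be uniformly approximated by paths avoiding a given algebraic subset of codimension at least $2$.

First, $\beta$ is the real part of a complex linear functional. Approximating this along $\sigma$ by a nowhere zero functional and taking the kernel, we obtain a continuous family of complex hyperplanes $W\subset\sigma^*T\sF$, on whose unit vectors $|\beta|\le\epsilon$.

Next, the trace of $h|_W$ is at least $\kappa$, so its largest eigenvalue is at least $\kappa/(n-1)>c$. Hermitian forms with a repeated eigenvalue have codimension $3$, so we may approximate $h|_W$ by a family with simple eigenvalues. A continuous unit section $w$ of the top eigenline of a sufficiently close approximation satisfies $h(w)\ge c$.

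Finally, approximate $q(w)\colon[0,1]\to\Cx$ by a nowhere zero function and lift its argument. This gives a continuous function $\theta$ with $\re(e^{2i\theta}q(w))\ge-\epsilon$.

For $v=e^{i\theta}w$, the right-hand side of \eqref{taylor} is at least
\[
-r\epsilon+\tfrac12r^2(c-\epsilon)-\tfrac18cr^2,
\]
which exceeds $T:=cr^2/4$ when $\epsilon$ is small. The leafwise geodesic flow is generated by a smooth vector field on the unit sphere bundle of $T\sF$, so the geodesics $\gamma_{v(\tau)}$ vary continuously with $\tau$, and define $H$.
\end{proof}

\section{Leafwise cohomology of transverse densities}\label{cohosn}

\begin{definition}
For $s\in\Cx$, let $A^j_s=\bigoplus_{p+q=j}A^{p,q}_s$ be the space of smooth complex leafwise $j$-forms on $M$ with values in $(N^*)^{s}$. In a chart, its elements are written $u\,(dt)^s$, with the rule $(dt')^s=(dt'/dt)^s(dt)^s$.

The transition functions are constant along the leaves, so $\dF$, $\pd$ and $\db$ act on $A^\bullet_s$ by differentiating $u$. Write $\sE_s$ for the sheaf of smooth leafwise constant sections of $(N^*)^s$.
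\end{definition}

The Poincar\'e lemma with parameters identifies $\Ho^*(M,\sE_s)$ with the cohomology of $(A^\bullet_s,\dF)$.

\subsection{$L^2$ estimates}

Fix $s$ with $m:=2\re s-1>0$.

\begin{definition}
Define an inner product on $A^j_s$ by
\[
\langle u\,(dt)^s,v\,(dt)^s\rangle:=\int_M\langle u,v\rangle_\omega\, e^{m\varphi}\,\frac{\omega^n}{n!}\wedge dt.
\]
\end{definition}

The integrand is independent of the chart: by \eqref{trans}, it changes by $dt'/dt$ raised to the power $-2\re s+m+1=0$. The completion is the usual space of $L^2$ sections of a vector bundle on $M$. We denote formal adjoints by $*$.

\begin{lemma}\label{BKN}
Set $D'=\pd+m\,\pd\varphi\wedge$, and interpret derivatives as distributions.
\begin{enumerate}
\item If $a$ is an $L^2$ form of type $(1,0)$ or $(0,1)$, with $\db a$ and $\db^*a$ in $L^2$, then
\[
\|\db a\|^2+\|\db^*a\|^2\ge m\kappa\|a\|^2.
\]
\item If $u$ is an $L^2$ section of $(N^*)^s$ with $\db u\in L^2$, then $D'u$ and $\pd u$ lie in $L^2$.
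\end{enumerate}
\end{lemma}
\begin{proof}
On each plaque, regard $e^{m\varphi}$ as a metric on the trivial holomorphic line bundle. Its Chern connection is $D'+\db$, and its curvature form is $-m\Theta$. By Fubini's theorem and a partition of unity, the formal adjoints of $D'$ and $\db$ computed on plaques agree with the formal adjoints on $M$. The Bochner--Kodaira--Nakano identity \cite[Ch.~VII]{Dem} is local, so holds on $A^{p,q}_s$:
\[
\db\db^*+\db^*\db=D'D'^*+D'^*D'+[-m\Theta,\Lambda_\omega].
\]
In a unitary frame diagonalising $\Theta$, the last term multiplies the coefficient of $dz_J\wedge d\bar z_K$ by
\[
m\Bigl(\sum_{k=1}^n\lambda_k-\sum_{j\in J}\lambda_j-\sum_{k\in K}\lambda_k\Bigr).
\]
This is at least $m\kappa$ in degree $1$, and is positive in degree $0$. Integrating over $M$ gives the inequality in (1) for smooth forms, and gives $\|D'u\|\le\|\db u\|$ for smooth sections.

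Friedrichs' lemma \cite[Ch.~VIII, \S3]{Dem} implies that for any first order operator $P$ with smooth coefficients on a closed manifold, smooth sections are dense in $\{a\in L^2: Pa\in L^2\}$ for the graph norm. No ellipticity is required. Applying it to $P=(\db,\db^*)$ and to $P=\db$ extends both inequalities. Since $\pd\varphi$ is bounded, $D'u\in L^2$ implies $\pd u\in L^2$.
\end{proof}

\begin{proposition}\label{L2sol}
If $a\in A^1_s$ satisfies $\dF a=0$, then $a=\dF u$ for some $L^2$ section $u$ of $(N^*)^s$.
\end{proposition}
\begin{proof}
We first solve $\db u=a^{0,1}$ by H\"ormander's argument \cite{Hor}. Let $Z$ be the closed subspace of $\db$-closed $L^2$ forms of type $(0,1)$, so $a^{0,1}\in Z$. Given $v\in A^{0,1}_s$, write $v=v_1+v_2$ with $v_1\in Z$ and $v_2\perp Z$. As $Z$ contains $\db A^0_s$, we have $\db^*v_2=0$, and hence $\db^*v_1=\db^*v$. Lemma \ref{BKN}(1) then gives
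\[
|\langle v,a^{0,1}\rangle|=|\langle v_1,a^{0,1}\rangle|\le(m\kappa)^{-1/2}\|a^{0,1}\|\,\|\db^*v\|.
\]
Thus $\db^*v\mapsto\langle v,a^{0,1}\rangle$ is a well-defined bounded functional. It is represented by some $u\in L^2$, which satisfies $\db u=a^{0,1}$.

By Lemma \ref{BKN}(2), the $(1,0)$-form $b=a^{1,0}-\pd u$ lies in $L^2$. We have
\[
\db b=\db a^{1,0}+\pd a^{0,1}=0,
\]
while $\db^*b=0$ for reasons of type. Lemma \ref{BKN}(1) shows that $b=0$.
\end{proof}

\subsection{Transverse regularity}

The equation $\dF u=a$ gives no local control over transverse derivatives. We obtain this from the dynamics, by the type of series used to linearise sequences of contractions (compare \cite{GK}).

\begin{theorem}\label{vanish}
For $\re s>\frac12$, we have $\Ho^0(M,\sE_s)=\Ho^1(M,\sE_s)=0$.
\end{theorem}
\begin{proof}
Take a closed form $a\in A^1_s$ and any $L^2$ solution of $\dF u=a$. By Proposition \ref{L2sol}, it suffices to show that $u$ is smooth, and that $u=0$ when $a=0$.

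Choose finitely many charts $B_\alpha\times I_\alpha$, with $B_\alpha$ a ball about $0$ and $I_\alpha$ an open interval, each relatively compact in a larger chart. Choose compact intervals $K_\alpha\subset I_\alpha$ such that the interiors of the sets $B_\alpha\times K_\alpha$ cover $M$. Reparametrise $t$ so that $\varphi(0,t)=0$ in each chart, and regard $I=\coprod I_\alpha$ as a transversal, containing $K=\coprod K_\alpha$.

In each chart, $a$ has a unique smooth leafwise primitive $u_\alpha\,(dt)^s$ vanishing on $z=0$. Therefore
\[
u=(u_\alpha(z,t)+f(t))\,(dt)^s
\]
for some $f\in L^2_{\mathrm{loc}}(I)$. Comparing these expressions along a chain of charts, we see that every holonomy map $g$ between intervals of $I$ satisfies
\begin{equation}\label{cocycle}
f=c_g+(g')^s\cdot(f\circ g)
\end{equation}
almost everywhere. Here $c_g$ is smooth, and is zero if $a=0$.

Every point of $M$ is joined to the interior of $K$ by a path in a plaque, along which $|\int\beta|$ is uniformly bounded. Lemma \ref{push}, applied to constant paths, thus gives for each $x\in K$ a holonomy germ $g$ with $g(x)$ in the interior of $K$ and $g'(x)<\frac12$. By compactness, there are $\delta>0$ and a finite set $\mathcal G$ of holonomy maps, each smooth on a compact interval, such that
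\begin{enumerate}
\item every $g\in\mathcal G$ has image in $K$ and satisfies $0<g'\le\frac12$;
\item for every $x\in K$, some $g\in\mathcal G$ is defined on $[x-\delta,x+\delta]$.
\end{enumerate}

Fix $x\in K$ and set $J=[x-\delta,x+\delta]$. We can choose $g_1,g_2,\ldots\in\mathcal G$ successively so that $G_k=g_k\circ\cdots\circ g_1$ is defined on $J$ for all $k$. With $G_0=\mathrm{id}$, iterating \eqref{cocycle} gives
\begin{equation}\label{series}
f=\sum_{j=0}^{k-1}(G_j')^s\cdot(c_{g_{j+1}}\circ G_j)+(G_k')^s\cdot(f\circ G_k)
\end{equation}
on $J$. The last term tends to zero in $L^2(J)$, because a change of variables gives
\[
\int_J(G_k')^{2\re s}|f\circ G_k|^2\,dt\le 2^{-km}\int_K|f|^2\,dt.
\]
In particular, $u=0$ if $a=0$.

It remains to show that the sum in \eqref{series} converges in $C^\infty(J)$. We claim that for every $r\ge1$, the derivatives of $G_j$ of orders $1,\ldots,r$ are $O(2^{-j})$. This holds for $r=1$. Assuming it for $r$, consider
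\[
\ell_j:=\log G_j'=\sum_{i<j}(\log g_{i+1}')\circ G_i.
\]
As $\mathcal G$ is finite, the chain rule shows that the derivatives of the $i$th summand of orders $1,\ldots,r$ are $O(2^{-i})$. The corresponding derivatives of $\ell_j$ are thus bounded independently of $j$. Hence the derivatives of $G_j'=e^{\ell_j}$ of order at most $r$ are $O(e^{\ell_j})=O(2^{-j})$, proving the claim for $r+1$.

The same bounds show that each derivative of $(G_j')^s=e^{s\ell_j}$ is $O(2^{-j\re s})$, and that each derivative of $c_{g_{j+1}}\circ G_j$ is bounded independently of $j$. The series therefore converges with all its derivatives, so $f$ is smooth near $K$ and $u$ is smooth on $M$.
\end{proof}

\section{The affine structure}\label{affsn}

\subsection{Existence and uniqueness}

\begin{definition}
A \emph{transversely affine structure} on $\sF$ is a maximal atlas of smooth foliated charts for which the transverse transition maps $t\mapsto t'(t)$ are locally given by elements of $\Aff^+(\R)$.
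\end{definition}

\begin{theorem}\label{affthm}
Let $M$ be a compact Levi-flat manifold of dimension at least $5$ whose normal bundle is positive, or more generally $\omega$-positive for a leafwise K\"ahler form $\omega$. Then the Levi foliation has a unique transversely affine structure.
\end{theorem}
\begin{proof}
Take an atlas of product charts with transverse co-ordinates $t_i$. The forms
\[
c_{ij}=d\log(dt_j/dt_i)
\]
define a \v{C}ech $1$-cocycle with values in $\sE_1$. The first \v{C}ech cohomology of any cover injects into sheaf cohomology, so Theorem \ref{vanish} gives smooth functions $f_i(t_i)$ with
\[
c_{ij}=f_i\,dt_i-f_j\,dt_j.
\]
Taking real parts, we may assume that the $f_i$ are real. Define new increasing transverse co-ordinates $\tau_i$ by solving $d\log(d\tau_i/dt_i)=f_i\,dt_i$. Then
\[
d\log(d\tau_j/d\tau_i)=f_j\,dt_j+c_{ij}-f_i\,dt_i=0,
\]
so the transition maps are affine.

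If $\tau$ and $\tilde\tau$ are local co-ordinates for two transversely affine structures, then the forms $d\log(d\tilde\tau/d\tau)$ glue to a global section of $\sE_1$. This vanishes by Theorem \ref{vanish}, so the structures agree.
\end{proof}

\begin{example}
The restriction on dimension is necessary. For a torsion-free cocompact group $\Lambda$ of automorphisms of the unit disc $\mathbb D$, the form
\[
\eta=\frac{1-|z|^2}{|e^{it}-z|^2}\,dt
\]
descends to $(\mathbb D\times S^1)/\Lambda$, and has $\Theta=-i\pd\db\log(1-|z|^2)>0$. This is Roussarie's example of a foliation with non-zero Godbillon--Vey class, so is not transversely affine.
\end{example}

\subsection{The developing map}

Continuing an affine co-ordinate over the universal cover gives a submersion $D\colon\tilde M\to\R$ and a homomorphism $\rho\colon\pi_1(M)\to\Aff^+(\R)$, with $D\circ\gamma=\rho(\gamma)\circ D$.

\begin{definition}
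Write $\chi\colon\pi_1(M)\to\R_{>0}$ for the linear part of $\rho$, and define $\Phi\colon\tilde M\to\R$ by $\eta=e^{-\Phi}dD$.
\end{definition}

We have $\Phi\circ\gamma=\Phi+\log\chi(\gamma)$. Thus $d\Phi$ descends to a closed $1$-form on $M$, whose restriction to the leaves is $\beta$.

The first part of the next theorem is analogous to Simpson's Lefschetz theorem for the leaves of a holomorphic $1$-form \cite{Sim}.

\begin{theorem}\label{devthm}
Under the hypotheses of Theorem \ref{affthm},
\begin{enumerate}
\item the fibres of $D$ are connected;
\item the image of $\rho$ is non-abelian, and $D$ is surjective;
\item every leaf of $\sF$ is dense in $M$.
\end{enumerate}
In particular, $D$ identifies the space of leaves of $\tilde M$ with $\R$.
\end{theorem}
\begin{proof}
Suppose that $D(x_0)=D(x_1)=t_0$. Join $x_0$ to $x_1$ by a path $\sigma$ in $\tilde M$, and choose $R$ with $|D\circ\sigma-t_0|<R$. Let $V$ be a vector field on $M$ with $\eta(V)=1$, let $\psi_r$ be its flow lifted to $\tilde M$, and set $C=\max_M|d\Phi(V)|$. Choose $T$ with $e^{T-C}>R$.

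Lifting the homotopy of Lemma \ref{push}, we obtain a path $\sigma'$ with $\Phi\circ\sigma'\ge T$, such that $\sigma'(\tau)$ and $\sigma(\tau)$ lie on the same leaf of $\tilde M$ for all $\tau$. In particular, $D\circ\sigma'=D\circ\sigma$. For $|r|\le1$ we have
\[
\frac{d}{dr}D(\psi_r\sigma'(\tau))=e^{\Phi(\psi_r\sigma'(\tau))}\ge e^{T-C}>R.
\]
Hence there is a unique $r(\tau)\in(-1,1)$ with $D(\psi_{r(\tau)}\sigma'(\tau))=t_0$. It is continuous in $\tau$, and vanishes at both ends. This gives a path in $D^{-1}(t_0)$ from the leaf of $x_0$ to the leaf of $x_1$, proving (1).

For (2), first observe that $\beta$ is not the leafwise differential of a smooth function on $M$, since such a function would be unbounded by Lemma \ref{push}. It follows that $\chi$ is non-trivial.

Suppose that the image of $\rho$ is abelian. It then fixes a point of $\R$, which we may take to be $0$, so $De^{-\Phi}$ descends to $M$. If this function has no zeros, then $\Phi-\log|D|$ is a smooth function on $M$ with leafwise differential $\beta$, which we have just excluded. Otherwise its zero set contains a compact leaf $L$. On $L$ we have $\Theta=d(i\db\varphi)$, so $\int_L\Theta\wedge\omega^{n-1}=0$. This contradicts $\sum_k\lambda_k>0$.

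The image of $\rho$ is therefore non-abelian, so contains a non-trivial translation. Conjugating by elements with $\chi\ne1$ gives arbitrarily small translations, so all orbits in $\R$ are dense. The image of $D$ is open and invariant, and hence equal to $\R$.

By (1), the preimage in $\tilde M$ of a leaf of $M$ is the preimage under $D$ of an orbit. It is dense because $D$ is open, giving (3).
\end{proof}

\subsection{Topological and arithmetic consequences}

\begin{corollary}\label{topcor}
Under the hypotheses of Theorem \ref{affthm},
\begin{enumerate}
\item $\Ho^1(M,\R)\ne0$, and $\pi_1(M)$ has exponential growth;
\item the Godbillon--Vey class of $\sF$ vanishes;
\item no closed transversal is central in $\pi_1(M)$, so $\sF$ is not transverse to the fibres of a circle bundle;
\item restriction to the leaves gives an isomorphism $\Ho^1(M,\Cx)\cong\Ho^1(A^\bullet_0,\dF)$.
\end{enumerate}
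\end{corollary}
\begin{proof}
The class $\log\chi$ is non-zero. The image of $\rho$ contains two contractions with distinct fixed points, and sufficiently high powers of these generate a free semigroup. This proves (1). For (2), we have $d\eta=-d\Phi\wedge\eta$ with $d\Phi$ closed.

If $\gamma$ is a closed transversal, then $D$ is strictly monotone along its lifts, so $\rho(\gamma)\ne1$. The centraliser of a non-trivial element of $\Aff^+(\R)$ is abelian, which gives (3). For (4), apply Theorem \ref{vanish} to the exact sequence of sheaves
\[
0\to\Cx\to\sE_0\xrightarrow{d}\sE_1\to0.\qedhere
\]
\end{proof}

\begin{remark}
Siu's theorem is a special case of (1). The components of the complement of a closed Levi-flat hypersurface $M\subset\bP^{n+1}$ are Stein, by the solution of the Levi problem in projective space. For $n\ge2$ this gives $\Ho^2_c(\bP^{n+1}\setminus M,\R)=0$, and hence $\Ho^1(M,\R)=0$.
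\end{remark}

\begin{corollary}\label{algcor}
Suppose in addition that the image of $\chi$ is generated by a single number $\lambda>1$, as happens when $b_1(M)=1$. Then $\lambda$ is algebraic, and all its conjugates have absolute value at least $\lambda^{-1/2}$.
\end{corollary}
\begin{proof}
If not, some field automorphism of $\Cx$ sends $\lambda$ to a number of the form $\lambda^{-s}$, with $\re s>\frac12$. Applying it to the coefficients of $\rho$ gives a non-abelian affine action $\rho'$ of $\pi_1(M)$ on $\Cx$, with linear part $\chi^{-s}$.

A partition of unity gives a smooth $\rho'$-equivariant map $f\colon\tilde M\to\Cx$, and $(\dF f)(dD)^s$ is then a closed element of $A^1_s$. Since $\Ho^1(M,\sE_s)=0$, we can modify $f$ to be constant on the leaves while remaining equivariant. Now $df\,(dD)^s$ is a global section of $\sE_{s+1}$, so vanishes. Thus $f$ is constant, and its value is fixed by $\rho'$. This forces the image of $\rho'$ to be abelian, a contradiction.
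\end{proof}

\section{Examples from number fields}\label{exsn}

\subsection{The construction}

Fix $n\ge1$ and a totally real number field $F$ of degree $n+1$, with embeddings $\sigma_0,\ldots,\sigma_n$ and ring of integers $\mathcal O_F$. Let $U$ be its group of totally positive units.

\begin{definition}
Let $\Gamma=\mathcal O_F\rtimes U$ act on $\Cx\times\bH^n$, with co-ordinates $z_j=x_j+iy_j$ for $0\le j\le n$, by
\[
z_j\mapsto\sigma_j(u)z_j+\sigma_j(a).
\]
Define
\[
X_F:=(\Cx\times\bH^n)/\Gamma,\qquad M_F:=(\R\times\bH^n)/\Gamma.
\]
\end{definition}

These quotients are not new. For $n=1$, $X_F$ is an open subset of an Inoue--Hirzebruch surface \cite{Ino}, and constructions of this kind in higher dimensions appear in \cite{San} and \cite{OT}. What concerns us is the curvature of the normal bundle.

\begin{theorem}\label{exthm}
The space $X_F$ is a complex manifold of dimension $n+1$, and $M_F\subset X_F$ is a compact real analytic Levi-flat hypersurface with positive normal bundle. Moreover, $M_F$ has a K\"ahler neighbourhood in $X_F$.
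\end{theorem}
\begin{proof}
Elements of $U$ have norm $1$, so the function $r=y_0y_1\cdots y_n$ is $\Gamma$-invariant. The co-ordinates
\[
(x_0,\ldots,x_n),\qquad(\log y_1,\ldots,\log y_n),\qquad r
\]
identify $\Cx\times\bH^n$ with $\R^{n+1}\times\R^n\times\R$. By Dirichlet's unit theorem, $U$ acts faithfully on the second factor as a lattice of translations. The subgroup $\mathcal O_F$ acts on the first factor as a lattice of translations, and trivially on the others. Hence $\Gamma$ acts freely and properly discontinuously, and $M_F=\{r=0\}$ is a bundle of $(n+1)$-tori over an $n$-torus. It is foliated by the images of the complex manifolds $\{x_0\}\times\bH^n$.

The form $\eta=y_1\cdots y_n\,dx_0$ is also $\Gamma$-invariant. It corresponds to $\varphi=-\sum_{j=1}^n\log y_j$, so
\begin{equation}\label{excurv}
\pd\varphi=\sum_{j=1}^n\frac{i\,dz_j}{2y_j},\qquad
\Theta=\sum_{j=1}^n\frac{i\,dz_j\wedge d\bar z_j}{4y_j^2}>0.
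\end{equation}

The same formula defines a closed semipositive form $\Theta$ on $X_F$. Using the operators $\pd,\db$ of $X_F$, the closed form $\Theta+i\pd\db(r^2)$ equals $\Theta+2i\,\pd r\wedge\db r$ at points of $M_F$. There $\pd r$ is a non-zero multiple of $dz_0$, so this form is positive on a neighbourhood of $M_F$.
\end{proof}

\begin{remark}
We can also make the ambient manifold compact. The end $r\to+\infty$ of $X_F$ is the Hilbert modular cusp of $\bH^{n+1}/\Gamma$. Multiplication by an element $\xi\in\mathcal O_F$ which is negative only at $\sigma_0$ identifies the other end with the cusp of $\bH^{n+1}/(\xi\mathcal O_F\rtimes U)$. Each cusp can be filled in by one point to give a normal complex space \cite{BB}. Resolving these two singularities embeds $X_F$ in a compact complex manifold. For $n\ge 2$ this cannot be K\"ahler, by \cite{Bru}.
\end{remark}

\subsection{The Diederich--Forn{\ae}ss index}

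\begin{definition}
Following \cite{AB}, define the \emph{Diederich--Forn{\ae}ss index} of a compact Levi-flat manifold to be the supremum of those $\epsilon\in(0,1)$ for which some metric on $N$ satisfies
\[
\Theta-\frac{\epsilon}{1-\epsilon}\,i\pd\varphi\wedge\db\varphi>0.
\]
If there are none, the index is $0$.
\end{definition}

\begin{corollary}\label{DFcor}
For every $n\ge1$, the largest Diederich--Forn{\ae}ss index of a compact Levi-flat manifold of dimension $2n+1$ is $1/(n+1)$, and it is attained by $M_F$.
\end{corollary}
\begin{proof}
The inequality in the definition says that $\Theta>0$ and $\frac{\epsilon}{1-\epsilon}|\pd\varphi|_\Theta^2<1$. On $M_F$, the formulae \eqref{excurv} give $|\pd\varphi|^2_\Theta=n$, so it holds for all $\epsilon<1/(n+1)$.

The upper bound is due to \cite{AB}, and we recall the argument. For any metric with $\Theta>0$, Stokes' theorem gives
\begin{align*}
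0=\int_Md(i\db\varphi\wedge\Theta^{n-1}\wedge\eta)
&=\int_M(\Theta-i\pd\varphi\wedge\db\varphi)\wedge\Theta^{n-1}\wedge\eta\\
&=\int_M\bigl(1-\tfrac1n|\pd\varphi|_\Theta^2\bigr)\,\Theta^n\wedge\eta.
\end{align*}
Thus $|\pd\varphi|^2_\Theta\ge n$ somewhere, which forces $\epsilon<1/(n+1)$.
\end{proof}

\begin{remark}
For $M_F$, the developing map is $x_0$, and the image of $\rho$ is $\sigma_0(\mathcal O_F)\rtimes\sigma_0(U)$. In general, Theorem \ref{devthm} reduces the transverse dynamics to those of a finitely generated non-abelian subgroup of $\Aff^+(\R)$. We have not determined which subgroups occur. In particular, outside the case of Corollary \ref{algcor}, I do not know whether $\chi$ must take algebraic values.
\end{remark}

\end{document}
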